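\documentclass[11pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{theorem}
\usepackage{indentfirst}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\g}{\mathrm{g}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\da}{\partial_{\alpha}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\numberwithin{equation}{section}

\begin{document}

\title{Interface evolution: rough water waves in 2-D}
\author{Claude}
\date{Autonomous unpublished manuscript}
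\maketitle

\begin{abstract}
We prove local existence for two-dimensional irrotational water waves without surface tension when the initial curve belongs to $H^k$ with $k>25/16$, a threshold one sixteenth of a derivative above scaling, or to the H\"older space $C^k$ with $k>21/16$. The trace of the velocity has half a derivative less. The data may be large, the curve may be closed or periodic, and gravity may vanish. The only geometric hypothesis is the arc-chord condition. Sobolev regularity is preserved, and in H\"older spaces the solution loses the same quarter of a derivative as the linear flow.
\end{abstract}

\section{Introduction}

We consider a perfect fluid of density one which fills a planar domain $\Omega(t)$ surrounded by vacuum:
\begin{equation}\label{euler}
u_t+u\cdot\nabla u=-\nabla P-(0,\g),\qquad \nabla\cdot u=\nabla\times u=0\quad\text{in }\Omega(t).
\end{equation}
Here $\g\ge0$, the pressure $P$ vanishes on $\partial\Omega(t)$, and this curve moves with the fluid. Either $\Omega(t)$ is the interior of a closed contour, or it is the region below a $2\pi$-periodic curve and the fluid is at rest at infinite depth.

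Let $z(\al,t)\in\mathbb C$ be the conformal parametrization of the curve and $V(\al,t)=u(z(\al,t),t)\in\mathbb C$. The arc-chord condition is the boundedness of
$$
\F(z)(\al,y)=\frac{|y|}{|z(\al)-z(\al-y)|},
$$
where $|y|\le\pi$ for a closed contour and $y\in\R$ for a periodic curve. In the second case the norms of $z$ refer to $z-\al$. We write $C^k$ for the H\"older--Zygmund spaces. By a solution we mean a pair $(z,V)$ which satisfies the contour equations (\ref{zV}--\ref{bA}) in the sense of distributions and gives a weak solution of \eqref{euler}, with $u$ and $P$ continuous up to the boundary.

A. C\'ordoba, D. C\'ordoba and F. Gancedo \cite{CCG} proved local existence in both geometries for curves in $H^k$, $k\ge4$, under the arc-chord and Rayleigh--Taylor conditions. Our main result is the following.

\begin{thm}\label{main}
Let $z_0$ be a closed or periodic curve with $\F(z_0)\in L^\infty$, and let $V_0$ be the trace of an incompressible and irrotational velocity field.

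(a) If $z_0\in H^k$ and $V_0\in H^{k-\frac12}$ with $k>\frac{25}{16}$, there exist $T>0$ and a solution with these data such that $(z,V)\in C([0,T];H^k\times H^{k-\frac12})$.

(b) If $z_0\in C^k$ and $V_0\in C^{k-\frac12}$ with $k>\frac{21}{16}$, there exist $T>0$ and a solution with these data such that $(z,V)\in L^\infty([0,T];C^{k-\frac14}\times C^{k-\frac34})$.
\end{thm}

No Rayleigh--Taylor hypothesis is needed. By a formula which goes back to Wu \cite{Wu}, the condition holds unless the motion is a rigid translation (section 2).

Both parts come from one estimate. In unit time a wave of frequency $\mu$ travels a distance $\mu^{-1/2}$ relative to the fluid. Accordingly, if $f_\mu$ are the Littlewood--Paley pieces of $f$, we set
$$
\|f\|_{X^s}=\sup_{\mu}\ \sup_{|I|=\mu^{-1/2}}\mu^s\Big(\frac1{|I|}\int_I|f_\mu|^2d\al\Big)^{1/2}.
$$
This space contains both $H^{s+\frac14}$ and $C^s$, and it is contained in $C^{s-\frac14}$.

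\begin{thm}\label{mainX}
Let $s>\frac5{16}$. Suppose that $z_0\in C^1$, $\F(z_0)\in L^\infty$, $1/\da z_0\in X^s$ and $V_0\in X^{s+\frac12}$. Then there exist $T>0$ and a solution for which $(1/\da z,V)$ is bounded in $X^s\times X^{s+\frac12}$ on $[0,T]$. The time depends only on $s$, these norms of the data, $\|\da z_0\|_{L^\infty}$, $\|\F(z_0)\|_{L^\infty}$, $\g$ and the initial minimum of the Rayleigh--Taylor function. Smooth data give a solution which is smooth on all of $[0,T]$.
\end{thm}

Well-posedness for large Sobolev data is due to Wu \cite{Wu}. In the notation of part (a) the scaling exponent is $k=3/2$. For graphs with $\g>0$, Alazard, Burq and Zuily obtained $k>2$ in \cite{ABZ} and $k>2-\frac1{24}$ in \cite{ABZ2}, and Ai \cite{Ai} obtained $k>15/8$. In conformal variables, Hunter, Ifrim and Tataru \cite{HIT} treated $k=2$. The lowest exponent that we know in the literature is $k\ge7/4$, due to Ai, Ifrim and Tataru \cite{AIT}, for data which are small in a scale invariant norm. For bounded domains, even with vorticity, Ifrim, Pineau, Tataru and Taylor \cite{IPTT} reach $k>2$. Wu \cite{Wu2} and Agrawal \cite{Ag} treat a different class of singular curves, with angled crests. In H\"older spaces, \cite{ABZ3} gives $k>2$ with a loss of half a derivative, and shows that the linear flow loses a quarter. The curves in part (b) need not belong to the critical space $H^{3/2}$.

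These papers also prove uniqueness in an appropriate sense. We prove existence and propagation of regularity, and we claim neither uniqueness nor continuous dependence for the rough solutions. We also leave open the range $3/2<k\le25/16$. Our argument stops at the interactions of six waves with nearly equal frequencies. After rescaling, $k=25/16$ corresponds to the time $\epsilon^{-8}$ obtained by Ifrim and Tataru \cite{IT2} for focusing cubic equations with data of size $\epsilon$.

The general scheme of the proof is that of \cite{IT2,IT3}. It combines frequency envelopes \cite{Tao}, balance laws with quartic corrections, and interaction Morawetz estimates in the spirit of Planchon and Vega \cite{PV}, which we use in the div-curl form of Wang and Zhou \cite{WZ}. Ifrim, Pineau and Tataru \cite{IPT} have developed such a scheme, with transported symbols and advected Morawetz estimates, for small water waves in dimension three and higher, and they announce work on dimension two. Quadratic normal forms for our problem appear in \cite{HIT,AIT}, and quartic corrections of the energy in \cite{Wu3}.

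Here the data are large and the velocity is far from Lipschitz. We localize with respect to the frequency of oscillation seen by a fluid particle, and a normal form with frozen coefficients reduces each piece to a local system (section 5). Reversibility allows us to remove the quartic self-interactions, including the nonlocal ones due to the mean flow (section 6). The remaining terms are controlled by estimates which are uniform under translations of the Lagrangian label (sections 3 and 7).

\section{The evolution equation}

For a closed contour we take $z(\al,t)=\Phi(e^{-i\al},t)$, where $\Phi$ maps the unit disc conformally onto $\Omega(t)$ and $\Phi(0,t)$ is a fluid particle. For a periodic curve, $z$ is the boundary value of a conformal map $\Phi$ of the lower half plane with $\Phi(\zeta)-\zeta$ bounded. Since $\bar u$ is holomorphic, $V$ has only frequencies $\ge0$. As in Dyachenko \cite{Dy} we use the unknowns
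$$
R=1/\bar z_\al,\qquad v=V-\widehat V(0),
$$
whose frequencies are $\ge-1$ and $\ge1$ respectively. The boundary conditions say that
\begin{equation}\label{zV}
z_t+bz_\al=V,\qquad V_t+bV_\al+i\g=iAR
\end{equation}
for two real functions $b$ and $A$. The second one, $A=-|z_\al|\partial_nP$, is the Rayleigh--Taylor function. A time dependent translation of $\al$ gives $\widehat b(0)=0$.

Let $D=-i\da$, let $\Pi$ be the projection onto frequencies $\ge1$, and put $\g_*=\g$ in the periodic case and $\g_*=0$ in the closed case. Then
\begin{equation}\label{bA}
b=2\re\Pi(v\bar R),\qquad A=\g_*+\B(v,v),\qquad
\B(f,g)=\tfrac12\big(Df\,\bar g+f\,\overline{Dg}-|D|(f\bar g)\big).
\end{equation}
Indeed $b-v\bar R=-(z_t-\widehat V(0))/z_\al$ has frequencies $\le0$, which gives $b$. Next,
$$
iA-\bar vv_\al=\bar z_\al\big(V_t+i\g+(b-\bar vR)v_\al\big)
$$
has frequencies $\ge0$ and mean $i\g_*$. This determines the real function $A$, and gives \eqref{bA} because $\B$ has symbol $\min(\xi_1,\xi_2)$ on positive frequencies. Comparing Fourier coefficients we also find
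\begin{equation}\label{RT}
A(\al)=\g_*+\frac1{8\pi}\int_{-\pi}^\pi\frac{|v(\al)-v(\al-y)|^2}{\sin^2(y/2)}\,dy\ \ge\ \g_*+\frac1{8\pi}\|v\|_{L^2}^2 .
\end{equation}
If $\g_*=0$ and $v=0$ initially, a rigid translation solves the problem. We exclude this case, so that $\min A>0$ at $t=0$.

Differentiating the first equation in \eqref{zV} we obtain the closed system
\begin{equation}\label{sys}
R_t+bR_\al=Rb_\al-R^2\bar v_\al,\qquad v_t+bv_\al=iAR\quad\text{modulo constants}.
\end{equation}
In particular
\begin{equation}\label{M}
(\partial_t+b\da)\log|R|^2=b_\al-M,\qquad M=2\re\big(\bar Rv_\al-\da\Pi(v\bar R)\big).
\end{equation}

\section{Preliminary estimates}

\subsection{The a priori bound}

Assume that $C_0^{-1}\le|R|,A\le C_0$ at $t=0$. We denote by $C_*$ constants depending only on $C_0$, and we fix a small $\eta>0$ depending only on $C_0$. The letters $\ka,\la,\mu,\nu$ stand for numbers $(1+\eta)^j$, $j\ge0$. Take $\psi$ real, even and smooth, equal to one on $[-1,1]$ and supported in $|\xi|\le1+\eta$. Put $\psi_1=\psi$, $\psi_\mu(\xi)=\psi(\xi/\mu)-\psi((1+\eta)\xi/\mu)$ for $\mu>1$, and $f_\mu=\psi_\mu(D)f$. Our unknown is
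$$
w=(R,D^{1/2}v).
$$

We treat two cases together: $\ell_\mu=\mu^{-1/2}$ for all $\mu$, or $\ell_\mu=1$ for all $\mu$. Let
$$
|f|_\mu^2=\mu^{1/2}\sup_{|I|=\ell_\mu}\int_I|f|^2d\al .
$$
Fix $\gamma=\frac5{16}+\delta$ with $0<\delta<\frac1{16}$, and $L,N\ge1$. An \emph{envelope} is a sequence such that
\begin{equation}\label{env}
1\le\ep_1\le N,\qquad(\mu/\nu)^L\le\ep_\nu/\ep_\mu\le(\mu/\nu)^\gamma\quad\text{for }\mu\le\nu .
\end{equation}

\begin{prop}\label{apriori}
There are $T_0>0$ and $B$, depending only on $C_0,\delta,L,N$, with the following property. If $(R,v)\in C([0,T];H^{10})$ solves \eqref{sys}, $T\le T_0$, and $|w_\mu(0)|_\mu\le\ep_\mu$ for an envelope, then $|w_\mu(t)|_\mu\le B\ep_\mu$ and $(2C_0)^{-1}\le|R|,A\le2C_0$ on $[0,T]$.
\end{prop}

The proof is completed in section 7. Define the Lagrangian flow by
$$
h_t(x,t)=b(h(x,t),t),\qquad h_x(x,0)=\big(A^{1/2}|R|\big)(h(x,0),0).
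$$
With this label the speed of a wave of frequency $\mu$ will be close to $\frac12\mu^{-1/2}$ everywhere. We regard functions of $(\al,t)$ also as functions of $(x,t)$, by composition with $h$, and we put
$$
\|f\|_\mu^2=\mu^{1/2}\sup_{|I|=\ell_\mu}\int_0^T\!\!\int_I|f|^2dxdt,\qquad [f]_\mu=\big\||f|^{1/2}\big\|_\mu^2 .
$$
Subdividing intervals gives $\|f\|_\mu\lesssim\|f\|_\nu$ for $\mu\lesssim\nu$, and likewise for $|\cdot|_\mu$.

Call $\mu<\nu$ \emph{separated} if $\nu>1.01\mu$. Our bootstrap hypotheses are the following. First, along each trajectory,
\begin{equation}\label{H}
|R|,\ A\text{ and }h_x\text{ differ from their initial values by factors in }[1-\eta,1+\eta].
\end{equation}
Second, for all $\mu$, all $\nu>\mu$ separated from $\mu$, and all $x_0\in\R$,
\begin{align}
\sup_{t\le T}|w_\mu(t)|_\mu&\le B\ep_\mu,\label{E}\\
\|w_\mu(x_0,\cdot)\|_{L^2(0,T)}&\le\mu^{1/16}\ep_\mu,\label{Ls}\\
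\big\||w_\mu(x+x_0,t)|\,|w_\nu(x,t)|\big\|_\nu&\le\mu^{1/16}\ep_\mu\ep_\nu,\label{T}\\
\big\||w_\mu|^3\big\|_\mu&\le\mu^{3/8}\ep_\mu^3.\label{S}
\end{align}
We shall recover them with $\eta/2$ in \eqref{H} and with the right sides halved. This proves the proposition by continuity in $T$. Indeed we may replace $\ep_\mu$ by $\max(\ep_\mu,\varsigma\mu^{-\gamma})$, so that only finitely many frequencies matter in the continuity argument, and let $\varsigma\to0$ at the end.

Implicit constants may depend on $C_0,\delta,L,N,B$. After choosing $B$ we choose a large threshold frequency $\Lambda$, and then a small $T_0$. We write $o(1)$ for quantities which can be made small by the last two choices.

By Bernstein's inequality and \eqref{E},
\begin{equation}\label{Linf}
\|w_\mu\|_{L^\infty}\lesssim\mu^{1/4}\ep_\mu\lesssim\mu^{-1/16-\delta},\qquad\|w_\mu\|_{L^2}\lesssim\mu^{-\gamma}.
\end{equation}
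Only the pieces $v_\mu$ with $\mu\gtrsim\ka$ contribute to $b_\ka$. Hence $R$ is bounded in $C^{1/16+\delta/2}\cap H^{5/16+\delta/2}$, and $v,b$ are bounded in $C^{9/16+\delta/2}\cap H^{13/16+\delta/2}$. The products in \eqref{sys} are then controlled by duality, and $w_t$ is bounded in $H^{-3}$. By interpolation and \eqref{RT},
\begin{equation}\label{equi}
R\text{ and }A\text{ have a uniform modulus of continuity in }(\al,t).
\end{equation}

\subsection{Estimates for products}

For $F_j\ge0$ we write $X\prec F_1\cdots F_n$ if there is a probability measure $\pi$ on $\R^n$, independent of $(x,t)$, such that
$$
|X(x,t)|\lesssim\int F_1(x+x_1,t)\cdots F_n(x+x_n,t)\,d\pi .
$$
The notation extends to sums. Since (\ref{E}--\ref{S}) are uniform under translations in $x$, Minkowski's inequality allows us to estimate $X$ as if it were the product.

The relation $\prec$ is stable under multiplication. Since $h$ is bi-Lipschitz, it is also stable under integral operators in $\al$ whose kernel is $O(\ka\langle\ka y\rangle^{-2})$, where $y$ is the displacement. Therefore it is stable under multilinear multipliers $m(\xi_1/\ka_1,\dots,\xi_n/\ka_n)$ with $m$ in a bounded subset of $C_c^\infty$, even if $m$ depends on the point.

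Let $W_\mu=|w_\mu|$ for $\mu>1$ and $W_1=1$. A \emph{term} of degree $n$, frequencies $\mu_1\le\dots\le\mu_n$ and \emph{size} $\varkappa$ is a function $X\prec\varkappa W_{\mu_1}\cdots W_{\mu_n}$. All degrees will be bounded by an absolute constant. In a sum, the sizes of terms with the same frequencies are added. Two sums will occur often:
$$
\bW_\la=\sum_{\nu\gtrsim\la}W_\nu,\qquad\bO_\la=\sum_{\nu\gtrsim\la}\ \sum_{\mu\le\nu}\min(1,\mu/\la)^{1/2}W_\mu W_\nu .
$$
By \eqref{env}, $\bW_\la$ satisfies \eqref{E}, \eqref{Ls}, \eqref{S} and \eqref{Linf} at frequency $\la$, up to constants. Moreover $\bO_\la\prec\la^{-1/16}\bW_\la$.

\begin{lemma}\label{triple}
If $X\prec W_{\mu_1}W_{\mu_2}W_{\mu_3}$ with $\mu_1\le\mu_2\le\mu_3$, then
\begin{equation}\label{tri}
\|X\|_{\mu_3}\lesssim\mu_1^{1/8}\mu_2^{1/4}\ep_{\mu_1}\ep_{\mu_2}\ep_{\mu_3}\lesssim\mu_2^{-\delta}\mu_1^{1/16}\ep_{\mu_1}\ep_{\mu_3}.
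\end{equation}
If $X\prec\bO_\la\bW_\ka$, then
\begin{equation}\label{OW}
\|X\|_{\max(\ka,\la)}\lesssim\la^{-\delta}\min(\ka,\la)^{1/16}\ep_\ka\ep_\la .
\end{equation}
\end{lemma}

Proof: If $\mu_1$ and $\mu_3$ are separated, use \eqref{T} for them and \eqref{Linf} for $\mu_2$. Otherwise use \eqref{S}. This gives \eqref{tri}.

For $\mu\le\nu$ and any $\ka$, \eqref{tri} bounds the norm of $W_\mu W_\nu W_\ka$ by $\min(\ka,\mu)^{1/8}\nu^{1/4}\ep_\mu\ep_\nu\ep_\ka$. With the weights of $\bO_\la$, the sum in $\mu$ contributes $\la^{-\gamma}\min(\ka,\la)^{1/8}$ and the sum in $\nu$ contributes $\la^{1/4}\ep_\la$. This proves \eqref{OW} with $W_\ka$, and one more geometric sum gives it with $\bW_\ka$. q.e.d.

\subsection{Estimates for the sources}

We call a sum of terms of degree $n\ge4$ \emph{admissible} at frequency $\la$ if each term satisfies:
\begin{enumerate}
\item[(i)] $\mu_n\gtrsim\la$, and $|\sum\pm\mu_j|\le\mu_n/100$ for some choice of signs;
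\item[(ii)] the size is $\lesssim(\mu_1\mu_n/\la)^{1/2}\log(2\mu_{n-2})$;
\item[(iii)] if $n=4$, both pairs $(\mu_1,\mu_3)$ and $(\mu_2,\mu_4)$ are separated.
\end{enumerate}

\begin{lemma}\label{source}
If $S$ is admissible, then $[S]_\la\le o(1)\ep_\la^2$, uniformly in $\la$.
\end{lemma}

Proof: By (i), $\mu_{n-1}\sim\mu_n$. We split the factors into two groups and use the Cauchy--Schwarz inequality. For $n=4$ the groups have indices $(1,3)$ and $(2,4)$. For $n=5$ they are $(1,5)$ and $(2,3,4)$; here $\mu_1,\mu_5$ are separated, because five nearly equal numbers cannot satisfy (i). For $n\ge6$ they are $(1,n-2,n)$ and $(2,3,n-1)$, and the other factors are put in $L^\infty$. We have
$$
\mu_1^{1/2}\,(\mu_1^{1/16}\ep_{\mu_1})(\mu_2^{1/16}\ep_{\mu_2})\lesssim\mu_2^{-2\delta},\qquad(\mu_n/\la)^{1/2}\ep_{\mu_n}^2\lesssim(\la/\mu_n)^{1/8}\ep_\la^2 .
$$
Thus, apart from the logarithm, \eqref{T} and \eqref{tri} bound the contribution of a term by $\mu_{n-2}^{-\delta}(\la/\mu_n)^{1/8}\ep_\la^2$. Using \eqref{E} for the two highest factors and \eqref{Linf} for the others, we can replace $\mu_{n-2}^{-\delta}$ by $T\mu_{n-2}^{1/2}$. For given $\mu_{n-2}$ and $\mu_n$, the number of choices of the other frequencies is at most a constant times a power of $\log(2\mu_{n-2})$. The lemma follows by summation. q.e.d.

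\section{The equation with frozen coefficients}

Fix $\la\ge\Lambda$ and put $\tau=\la^{1/2}$, $f^\flat=\sum_{\mu\le\eta\la}f_\mu$, and
$$
\beta=b^\flat,\quad\rho=R^\flat,\quad\sigma=\g_*+\B(v^\flat,v^\flat),\quad a=\sigma|\rho|^2,\quad c=(\rho,\sigma),\quad D_t=\partial_t+\beta\da .
$$
Then $|\rho-R|+|\sigma-A|=o(1)$ and $|\beta-b|\lesssim\la^{-9/16}$.

Our multipliers will depend smoothly on $c$, and they are \emph{frozen}: to compute their value at a point $\al$ we treat $c(\al,t)$ as a constant. If $X$ is a frozen multilinear expression in $w$, then
\begin{equation}\label{chain}
D_tX=\partial_cX\cdot D_tc+\partial_\beta X,
\end{equation}
where $\partial_\beta$ acts on the factors $w$ as $\partial_t+\beta\da$ with $\beta$ frozen too.

At the point under consideration put $f^\circ=f-f^\flat(\al)$, except that $A^\circ=A-\sigma$. Then $b=\bar\rho v+\rho\bar v+\tilde b$ with $\tilde b=2\re\Pi(v\overline{R^\circ})$. Substitution in \eqref{sys} gives
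\begin{equation}\label{frozen}
\partial_\beta R=|\rho|^2v_\al+Q_R+C_R,\qquad\partial_\beta v=i\sigma R+Q_v+C_v,
\end{equation}
the second equation modulo constants, where
\begin{align*}
Q_R&=\rho\,\da(\tilde b-R^\circ\bar v^\circ)+\bar\rho(R^\circ v_\al-v^\circ R_\al),&
C_R&=R^\circ\tilde b_\al-\tilde b^\circ R_\al-(R^\circ)^2\bar v_\al,\\
Q_v&=-(\bar\rho v^\circ+\rho\bar v^\circ)v_\al+i\rho A^\circ,&
C_v&=-\tilde b^\circ v_\al+iA^\circ R^\circ .
\end{align*}
By the \emph{linear flow} we mean \eqref{frozen} without $Q$ and $C$.

Let $\cR_j$ be the class of sums of terms of degree at least $j$ and size
$$
\lesssim\min(1,\mu_1/\la)^{1/2}\max(\la,\mu_n)^{1/2}.
$$
Multiplication by terms of degree $i$ and size $\min(1,\mu_1/\la)^{1/2}$ maps $\cR_j$ into $\cR_{j+i}$.

We also keep track of the total frequency. A term has \emph{carrier} $\xi$ if
$$
\Big|\sum\pm\mu_j-\xi\Big|\le C_*\eta\max(\la,\mu_n),
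$$
with the sign $-$ for conjugated factors. Carriers add in products. The frozen quantities have frequency at most $2\eta\la$, so the terms in the expansion of $\partial_\beta w_\nu$ have carrier $\nu$, and those of the derivatives of $c$ and $\beta$ have carrier $0$. Therefore differentiation preserves carriers.

\subsection{Estimates for $Q$ and $C$}

\begin{lemma}\label{exp}
Let $\nu\lesssim\la$, $m\in C_c^\infty(\R)$, and write $\theta=\min(1,\mu_1/\nu)$ for each term.

(a) At $\al+y$, the expansions of $R^\circ$, $A^\circ$, $\nu^{1/2}v^\circ$ and $\nu^{1/2}b^\circ$ have size $\theta^{1/2}$, up to a power of $\langle\nu y\rangle$.

(b) At $\al$, the expansions of $m(D/\nu)Q_R$ and $\nu^{1/2}m(D/\nu)(Q_v+C_v)$ have size $(\nu\theta)^{1/2}$, and that of $m(D/\nu)C_R$ has size $(\nu\theta)^{1/2}+\mu_n^{1/2}\theta$.
\end{lemma}

Proof: The kernel of $m(D/\nu)$ absorbs the powers of $\langle\nu y\rangle$, so we omit them. Let $\theta_\mu=\min(1,\mu/\nu)$. Subtracting the value at $\al$ from a function with frequencies $\lesssim\mu$ gains $\theta_\mu$. If $\mu>\eta\la$ nothing is subtracted, but then $\theta_\mu\sim1$. Thus $R_\mu^\circ$ has size $\theta_\mu$ and $v_\mu^\circ$ has size $\mu^{-1/2}\theta_\mu$.

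For $\mu\le\mu'$ the function $\B(v_\mu,v_{\mu'})$ has size $(\mu/\mu')^{1/2}$. Indeed it equals $Dv_\mu\bar v_{\mu'}$ if $\mu\ll\mu'$, and otherwise we decompose $|D|$ into pieces of frequency $\ka\lesssim\mu$ and size $\ka$. Its contribution to $A^\circ$ therefore has size $(\mu/\mu')^{1/2}\theta_{\mu'}\le\theta_\mu^{1/2}$.

The contribution of $v_\mu$ and $R_{\mu'}$ to $\tilde b_\ka$ vanishes unless $\ka\lesssim\mu$. It involves $R^\circ$ at distance $1/\min(\ka,\nu)$ from $\al$, so it has size $d_\ka=\mu^{-1/2}\min(1,\mu'/\min(\ka,\nu))$. Hence
\begin{equation}\label{bsum}
\sum_{\ka\le\nu}\ka d_\ka\lesssim\min(\mu,\mu',\nu)^{1/2},\qquad
\sum_{\ka>\nu}(\nu\ka)^{1/2}d_\ka\lesssim\nu^{1/2}\theta_{\mu'},\qquad
\sum_{\ka>\nu}\ka d_\ka\lesssim\mu^{1/2}\theta_{\mu'},
\end{equation}
and the last two sums are empty unless $\mu\gtrsim\nu$. The first two bounds complete (a).

In $Q_R$ every derivative falls on a frequency $\lesssim\nu$. In the first part the derivative is outside, and in the second part no factor is conjugated. So the sizes just found give the claim for $Q_R$. The claims for $A^\circ$, $A^\circ R^\circ$, $(R^\circ)^2\bar v_\al$ and $R^\circ\tilde b_\al$ follow by multiplying sizes and using \eqref{bsum}.

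There remain the products $f_\ka^\circ\,\da g_\mu$, with $f=v,\bar v,\tilde b$ and $g=R,v$. They survive $m(D/\nu)$ only if $\mu\lesssim\max(\ka,\nu)$, and then
$$
\theta_\ka\,\mu\lesssim\ka\,\theta_\mu,\qquad\nu^{1/2}\theta_\ka\,\mu^{1/2}\lesssim\min\big(\ka,(\nu\ka)^{1/2}\big)\theta_\mu^{1/2}.
$$
The first inequality and \eqref{bsum} handle $\tilde b^\circ R_\al$. The second one handles the products in $Q_v$ and $C_v$. q.e.d.

\subsection{Estimates for the coefficients}

\begin{lemma}\label{coef}
Let $\s=\bar\rho\,\da v^\flat$. Then $\s$ and $\tau^{-1}\rho_\al$ belong to $\cR_1$, and
$$
D_t\rho-\s\rho,\qquad\beta_\al-\s-\bar\s,\qquad D_t\sigma,\qquad\tau^{-1}\sigma_\al,\qquad\cE:=a^{-1}D_ta-\beta_\al
$$
belong to $\cR_2$. Every term of $D_t\sigma$ and $\sigma_\al$ has a frequency $\le\eta\la$.
\end{lemma}

Proof: The claims for $\s$, $\rho_\al$ and $\sigma_\al$ are immediate from the sizes above. The claim for $D_t\rho=(\partial_\beta R)^\flat$ is Lemma \ref{exp}(b) with $\nu\sim\la$, and that for $\beta_\al$ is the first bound in \eqref{bsum}.

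The function $\sigma-\g_*$ is a sum of products $(\mu/\mu')^{1/2}f\bar g$ with $\mu\le\mu'\le\eta\la$, of their conjugates, and of expressions $(\ka/\mu)k(D/\ka)(f\bar g)$ with $\ka\lesssim\mu\sim\mu'$ and $k\in C_c^\infty$. Here $f,g$ are smooth multipliers of $\mu^{1/2}v_\mu$ and $\mu'^{1/2}v_{\mu'}$. When $D_t$ falls on $f$ or $g$, Lemma \ref{exp}(b) gives terms of degree at least two and size $\mu_1^{1/2}$.

The commutator of $D_t$ with $k(D/\ka)$ contributes an average over $|y|\sim1/\ka$ of
$$
(\ka/\mu)\,\big(\beta(\al)-\beta(\al+y)\big)\,\da(f\bar g)(\al+y).
$$
By Lemma \ref{exp}(a) with $\nu=\ka$, this has degree at least three and size $\mu_1^{1/2}$. The sum in $\ka$ costs $\log2\mu$, which we absorb by estimating $g$ with \eqref{Linf}. This proves the claim for $D_t\sigma$, and that for $\cE$ follows. q.e.d.

\subsection{Estimates for a pair with low output frequency}

\begin{lemma}\label{pair}
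Let $\ka\lesssim\la\lesssim\nu$ and $k\in C_c^\infty$, and let $f,g$ be smooth multipliers of $w$ supported at frequencies $\sim\nu$. Then $\partial_\beta\,k(D/\ka)(f\bar g)$ equals its value under the linear flow, plus an element of $(\la/\ka)^{1/2}\cR_3$.
\end{lemma}

Proof: We may assume $\nu\ge\la$. Let $\beta^\nu,c^\nu$ be the coefficients defined with $\nu$ in place of $\la$. At each point $\al+y$ we expand $f_t$ and $g_t$ by \eqref{frozen}, with $\beta^\nu,c^\nu$ frozen at that point. There are three errors.

By Lemma \ref{exp}(b), the nonlinear terms have size $\min(1,\mu_1/\nu)^{1/2}\max(\nu,\mu_n)^{1/2}$. Since $\mu_n\gtrsim\nu$, they belong to $\cR_3$.

Replacing $c^\nu(\al+y)$ by $c(\al)$ in the linear flow costs terms of size $\nu^{1/2}\min(1,\mu_1/\ka)^{1/2}$, by Lemma \ref{exp}(a). They belong to $(\la/\ka)^{1/2}\cR_3$.

Finally there is the term $(\beta(\al)-\beta^\nu(\al+y))\,\da(f\bar g)(\al+y)$. Integrating by parts in $y$, we find $f\bar g$ multiplied by $\ka(\beta^\nu(\al+y)-\beta(\al))$ or by $\da\beta^\nu(\al+y)$. By Lemma \ref{exp}(a) and \eqref{bsum} both have size at most $\min(\nu,\mu_1)^{1/2}$, so these terms belong to $\cR_3$. q.e.d.

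\section{The evolution equation in terms of $q$ and $p$}

For $\omega=\pm\sqrt{aD}$, the frozen expression
$$
U^\pm=\bar\rho\,(\sigma\Pi R+\omega v)
$$
satisfies $\partial_\beta U^\pm=i\omega U^\pm$ under the linear flow. Let $\phi$ be real, smooth and supported within distance $20\eta$ of $\pm1$, and put
$$
q^{(1)}=\phi(\omega/\tau)U^\pm,\qquad p^{(1)}=(\omega/\tau)\phi(\omega/\tau)U^\pm .
$$

\begin{prop}\label{nf}
There are frozen bilinear expressions $q^{(2)},p^{(2)}\prec\bO_\la$ such that $q=q^{(1)}+q^{(2)}$ and $p=p^{(1)}+p^{(2)}$ satisfy
\begin{equation}\label{qp}
D_tq=i\tau p+G_q,\qquad D_tp=\tau^{-1}a\,q_\al+G_p,\qquad G_q,G_p\in\cR_3 .
\end{equation}
The terms of $q$, $p$ and $\la^{-1}q_\al$ have size $\min(1,\mu_1/\la)^{1/2}$. These terms and those of $G_q,G_p$ have carrier $\la/a$.
\end{prop}

Proof: \emph{The quadratic error.} Insert $q^{(1)},p^{(1)}$ in \eqref{qp}. The linear terms cancel. By \eqref{chain} and Lemmas \ref{exp} and \ref{coef}, the errors are, modulo $\cR_3$, two frozen bilinear expressions $S_q,S_p$. They come from $Q_R$, $Q_v$, the part $\s\rho$ of $D_t\rho$, and $\rho_\al$.

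The mode $0$ of $R$ does not occur as an input. The terms containing its mode $-1$ are $\prec W_1W_1W_\nu$ with $\nu\sim\la$, and we include them in $\cR_3$. In the other terms we write both inputs by means of $U^\pm$. Their frequencies are $0<\xi_1\le\xi_2$, and the total frequency $\xi_3=\xi_2\pm\xi_1$ is within $C_*\eta\la$ of $\la/a$. In particular $\Pi$ and $|D|$ act away from the origin. From the formulas for $Q_R,Q_v$ we see that the symbols are:
\begin{itemize}
\item for $\xi_1\ll\la$, the product of $\tau r$ and a smooth function of $(r,\xi_2/\la)$, where $r=(\xi_1/\la)^{1/2}$;
\item for $\xi_1\sim\xi_2\sim\nu\gtrsim\la$, the product of $\tau$ and a uniformly smooth function of $(\xi_1/\nu,\xi_2/\nu,\xi_3/\la)$.
\end{itemize}

\emph{A cancellation.} Let us compute the part of order $\tau r$ in the first region. A low input $R$ gives $O(\tau r^2)$. For a low input $v$ we may replace $v^\circ(\al+y)$ by $y\,\da v^\flat(\al)$, and we have $\B(v,v^\flat)=iv\,\da\bar v^\flat$. So for a multiplier $m$ at frequency $\la$, to this order,
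\begin{align*}
m(D)Q_R&=(\s-\bar\s)\,m(D)R-(\s+\bar\s)\,(\xi m')(D)R,\\
m(D)Q_v&=-(\s+\bar\s)\,m(D)v-(\s+\bar\s)\,(\xi m')(D)v .
\end{align*}
Our multipliers are functions of $a\xi$, and $D_ta=(\s+\bar\s)a$ to this order, so the terms with $\xi m'$ cancel. Adding the contribution of $D_t\bar\rho=\bar\s\bar\rho$ we get
\begin{equation}\label{lead}
(S_q,S_p)=\s\,(1,\omega/\tau)\,\phi(\omega/\tau)\,\bar\rho\,(\sigma R-\omega v)+O(\tau r^2).
\end{equation}
The frozen system \eqref{qp} is diagonalized by $p\pm\tau^{-1}\sqrt{a\xi_3}\,q$, with eigenvalues $\pm i\sqrt{a\xi_3}$. The vector $(1,\omega/\tau)$ corresponds to the eigenvalue $i\omega$, while the high input in \eqref{lead} oscillates with frequency $-\omega$. Therefore the symbol is $O(\tau r^2)$ whenever the high input and the output lie on the same branch.

\emph{The correction.} We define $q^{(2)},p^{(2)}$ so that, under the linear flow, they cancel $S_q,S_p$. In diagonal form this amounts to dividing the symbols by $i\Theta$, where
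$$
\Theta=\sqrt a\,\big(\pm\sqrt{\xi_1}\pm\sqrt{\xi_2}\pm\sqrt{\xi_3}\big).
$$
Order the three frequencies as $k_1\le k_2<k_1+k_2$, and note that
$$
\sqrt{k_1+k_2}-\sqrt{k_2}=\frac{k_1}{\sqrt{k_1+k_2}+\sqrt{k_2}}\le\frac12\sqrt{k_1}.
$$
If the two largest roots enter $\Theta$ with opposite signs, then $\Theta/\sqrt{k_1}$ is a smooth nonvanishing function of $\sqrt{k_1/k_2}\in[0,1]$. Otherwise the same is true of $\Theta/\sqrt{k_2}$. So the only small divisor is $|\Theta|\sim\tau r$, in the first region with equal branches, and there the symbol is $O(\tau r^2)$.

It follows that the symbols of $q^{(2)},p^{(2)}$ have the form described in the list above, without the factor $\tau$. This gives the stated sizes and carriers, also for $q_\al$ since $\xi_3\sim\la$.

\emph{The remainder.} When $D_t$ or $\tau^{-1}\da$ falls on the coefficient $c$ in $q^{(2)},p^{(2)}$, we get terms of $\cR_3$ by Lemma \ref{coef}. It remains to consider the nonlinear part of $\partial_\beta$ acting on the inputs. For inputs of frequency above $\la/\eta$ we use Lemma \ref{pair} with $\ka\sim\la$. For an input of frequency $\sim\la$ we use Lemma \ref{exp}(b). For a low input, of frequency $\nu$, the same lemma gives the size
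$$
\sum_{\nu\lesssim\la}\Big(\frac\nu\la\Big)^{1/2}\Big(\min(\nu,\mu_1)^{1/2}+\mu_n^{1/2}\min\Big(1,\frac{\mu_1}\nu\Big)\Big)\lesssim\min\Big(1,\frac{\mu_1}\la\Big)^{1/2}\max(\la,\mu_n)^{1/2}.
$$
All these terms belong to $\cR_3$. q.e.d.

\section{The balance laws}

Let $\cD X=X_t+\da(\beta X)$, and set
$$
n=\re(p\bar q),\qquad e=a^{-1}|p|^2+\la^{-1}\im(\bar qq_\al).
$$
We have $\cD(X/a)=(D_tX-\cE X)/a$ and $\cD\im(\bar qq_\al)=2\im(\overline{D_tq}\,q_\al)+\da\im(\bar qD_tq)$. Hence \eqref{qp} gives the laws of wave action and of energy:
\begin{align}
\cD(n/a)-\frac1{2\tau}\da|q|^2&=\frac1a\big(\re(G_p\bar q+p\bar G_q)-\cE n\big),\label{act}\\
\cD e-\da\Big(\frac n\tau+\frac1\la\im(\bar qG_q)\Big)&=\frac1a\big(2\re(\bar pG_p)-\cE|p|^2\big)+\frac2\la\im(\bar G_qq_\al).\label{ene}
\end{align}

The right sides belong to $\cR_4$, have carrier $0$, and contain a frequency $\gtrsim\la$. For $\eta$ small they satisfy conditions (i) and (ii) of section 3.3. We call \emph{exceptional} the quartic terms which violate (iii). In such a term three frequencies agree within one percent. Since the carrier is $0$, there are two possibilities:
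\begin{itemize}
\item these three factors have the same sign, and the fourth has the opposite sign and about three times their frequency;
\item all four frequencies are nearly equal, and exactly two factors are conjugated.
\end{itemize}
One factor comes from $q^{(1)}$ or $p^{(1)}$, so all four frequencies lie in $[\la/C_*,C_*\la]$.

\begin{prop}\label{laws}
One can add terms $\prec\bO_\la^2$ to the densities in (\ref{act}--\ref{ene}), and terms $\prec\tau^{-1}(\log\la)\bO_\la^2$ to the fluxes, so that the right sides become admissible.
\end{prop}

Proof: \emph{Structure of the exceptional terms.} They contain no frequency below $2\eta\la$ or above $\la/\eta$. By the proof of Proposition \ref{nf}, they can only arise from $C_R$ and $C_v$, from the quadratic parts of $D_t\rho$ and $\beta_\al$, or from inserting $Q_R,Q_v$ in $q^{(2)},p^{(2)}$. So their sum is a real-valued frozen quartic expression. We write it in terms of $U^\pm$ and $\overline{U^\pm}$, with symbols $i\tau m$, and we make two observations.

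First, \emph{$m$ is real}. To see this, express everything by means of $\bar\rho R$, $\bar\rho v$ and the real parameters $|\rho|^2,\sigma$. Then $U^\pm$, $b$, $A$, $q^{(1)}$ and $p^{(1)}$ have real symbols. By \eqref{sys}, both $\da$ and $\partial_t$ turn real symbols into imaginary ones, and conjugation preserves each of the two types. So $S_q,S_p$ are imaginary, $q^{(2)},p^{(2)}$ are real, and $G_q,G_p,\cE$ and the right sides of (\ref{act}--\ref{ene}) are imaginary.

Second, $m$ is a finite sum of pieces, each of which is smooth in $c$ and $\xi_j/\la$ except for its dependence on one difference $d=(\xi_i-\xi_j)/\la$ between a factor and a conjugated factor. \emph{This dependence is Lipschitz, and smooth in $\sqrt{|d|}$ on each side of $d=0$.} Indeed the nonsmooth multipliers are the following. The operator $|D|$ in $A$ contributes $|d|$. The projection $\Pi$ in $\tilde b$ occurs only in $\tilde b_\al$ or $\tilde b^\circ$, so it is multiplied by a smooth symbol vanishing at $d=0$. Finally, the low input of $q^{(2)}$ or $p^{(2)}$ carries $\sqrt{|d|}$ times a smooth function of $\sqrt{|d|}$, and when it is replaced by $(Q_R,D^{1/2}Q_v)$ we gain a second factor $\sqrt{|d|}$.

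\emph{The available corrections.} Let $\Sigma=\sum\pm\xi_j$ and $\Theta=\sum\pm\omega_j$ be the total frequencies in space and time. Consider a frozen quartic expression $X$ whose symbol $m_1$ is supported where $\xi_j\sim\la$ and $|\Sigma|\le C_*\eta\la$. Assume that $m_1$ has the regularity just described, with ``Lipschitz'' replaced by ``continuous''. Decomposing in $d$ and separating variables by the Fourier transform, we write $X$ as a smooth expression plus superpositions of
\begin{equation}\label{pieces}
(\ka/\la)^{1/2}\,k(D/\ka)(f_1\bar f_2)\cdot f_3\bar f_4,\qquad\ka\lesssim\la .
\end{equation}
If $m_1$ is Lipschitz, the first factor improves to $\ka/\la$.

Thus $X\prec\bO_\la^2$. By Lemmas \ref{exp}--\ref{pair}, $\cD X$ has symbol $i\Theta m_1$ and $\tau^{-1}\da X$ has symbol $i\tau^{-1}\Sigma m_1$, up to terms in $\cR_5$ with carrier $0$, which are admissible. Note that the first factor in \eqref{pieces} compensates the loss in Lemma \ref{pair}. It is therefore enough to write $\tau m=\Theta m_1+\tau^{-1}\Sigma m_2$ with two such symbols.

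\emph{The first type.} Here $\Theta$ is close to $\sqrt{a\xi_1}\,(\pm1\pm1\pm1\pm\sqrt3)$, so $|\Theta|\sim\tau$ and we take $m_1=\tau m/\Theta$.

\emph{The second type.} Label the factors as $U^{\iota_1}\overline{U^{\iota_2}}U^{\iota_3}\overline{U^{\iota_4}}$, $\iota_j=\pm$, in such a way that $d=(\xi_1-\xi_2)/\la$. Use as coordinates $d$, $\Sigma$, $\zeta=(\xi_1+\xi_2)/2\la$ and $\zeta'=(\xi_3+\xi_4)/2\la$. We claim that we may assume, on $\Sigma=0$,
\begin{equation}\label{sym}
m_{\iota_1\iota_2\iota_3\iota_4}(d,\zeta,\zeta')=-m_{\iota_2\iota_1\iota_4\iota_3}(-d,\zeta,\zeta')=m_{\iota_3\iota_4\iota_1\iota_2}(-d,\zeta',\zeta).
\end{equation}
The first symmetry is obtained by averaging the expression with its conjugate, since $m$ is real. For the second one we exchange the two pairs. This requires moving the multiplier in \eqref{pieces} from $Y=f_1\bar f_2$ to $Z=f_3\bar f_4$. If $k_\ka$ is its kernel, then
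$$
\int k_\ka(y)\big(Y(\al+y)Z(\al)-Y(\al)Z(\al-y)\big)dy=\da\int k_\ka(y)\int_0^yY(\al+y')Z(\al+y'-y)\,dy'dy .
$$
The double integral is $\prec\ka^{-1}|Y||Z|$, and it comes with the coefficient $\tau\ka/\la$ because $m$ is Lipschitz. Summing in $\ka$ we obtain a flux $\prec\tau^{-1}(\log\la)\bO_\la^2$. The derivative of its coefficient $c$ gives admissible quintic terms. The two symmetries commute, and \eqref{sym} follows.

On $\Sigma=0$ we have
$$
\frac{\Theta}{\tau\sqrt a}=\iota_1\sqrt{\zeta+d/2}-\iota_2\sqrt{\zeta-d/2}+\iota_3\sqrt{\zeta'-d/2}-\iota_4\sqrt{\zeta'+d/2}.
$$
Near the support of $m$, this is a smooth nonvanishing function multiplied by
$$
\begin{cases}
d\,(\zeta-\zeta')&\text{if }\iota_1=\iota_2=\iota_3=\iota_4,\\
d&\text{if }\iota_1=\iota_2\ne\iota_3=\iota_4,\\
\zeta-\zeta'&\text{if }\iota_1=\iota_4\ne\iota_2=\iota_3,\\
1&\text{otherwise.}
\end{cases}
$$
By \eqref{sym}, $m$ is odd in $d$ in the first two cases, so it equals $d$ times a smooth function of $(\sqrt{|d|},\zeta,\zeta')$. In the first and third cases it is antisymmetric in $(\zeta,\zeta')$. Hence in every case the quotient $\tau m/\Theta$ on $\Sigma=0$ is continuous, smooth in $\zeta,\zeta'$, and smooth in $\sqrt{|d|}$ on each side of $0$.

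Let $m_1$ be this quotient times a cutoff in $\Sigma/(\eta\la)$. Then $\tau m-\Theta m_1$ is smooth in $\Sigma$ and vanishes at $\Sigma=0$, which defines $m_2$. Taking the real parts of the corrections finishes the proof. q.e.d.

\section{A priori energy estimates}

We now improve (\ref{H}--\ref{S}).

\subsection{Estimates for the flow and for low frequencies}

In \eqref{M}, the contribution of $R_\mu$ and $v_\nu$ to $M$ is $-2\re(v_\nu\da\bar R_\mu)$ if $\mu\ll\nu$, and $2\re(\bar R_\mu\da v_\nu)$ if $\nu\ll\mu$. Including the case $\mu\sim\nu$ we get $M\prec\sum_{\mu\le\nu}\mu^{1/2}W_\mu W_\nu$. By \eqref{Ls} and \eqref{Linf},
$$
\sup_x\int_0^T|M|\,dt\lesssim\sum_{\mu\le\nu}\mu^{1/2}\min\big(T,(\mu\nu)^{-1/4-\delta}\big)=o(1).
$$
Since $\partial_t\log(h_x/|R|^2)=M$ along trajectories and $b$ is bounded, this estimate and \eqref{equi} improve \eqref{H}.

For $\mu\le C_*\Lambda$, the bound on $w_t$ gives $|w_\mu(t)|_\mu\le2\ep_\mu$ if $T$ is small. For these $\mu$ the hypotheses (\ref{Ls}--\ref{S}) improve as well, because \eqref{E} and \eqref{Linf} bound their left sides with a factor $T^{1/2}$. From now on $\mu>C_*\Lambda$.

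\subsection{The laws in the Lagrangian variable}

Let $\phi_\pm$ be a fixed bump function, rescaled so that it equals one within distance $10\eta$ of $\pm1$ and is supported within distance $20\eta$. Let $q=q_\la^\pm$ and $p=p_\la^\pm$ be the corresponding functions, and put
$$
\tilde q(x,t)^2=\int\eta\la\langle\eta\la x'\rangle^{-4}|q(x+x',t)|^2dx' .
$$
Up to errors $\prec\bO_\la$ we have
\begin{equation}\label{rec}
|q|\le C_*\tilde q,\qquad|p\mp q|\le C_*\eta\,\tilde q,\qquad|w_\mu|\le C_*(\tilde q_\la^++\tilde q_\la^-)\ \text{ where }|a\mu/\la-1|\le10\eta .
\end{equation}
Indeed, with frozen coefficients, $q^{(1)}$, $\eta^{-1}(p^{(1)}\mp q^{(1)})$ and $w_\mu$ are obtained from the functions $q^{(1)}$ by bump multipliers of width $\eta\la$. Unfreezing the coefficients costs terms $\prec\bO_\la$, by Lemma \ref{exp}(a).

A corrected law $\cD F_0+\da J_0=S$ from Proposition \ref{laws} becomes
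$$
\partial_tF+\partial_xJ=h_xS,\qquad F=h_xF_0,\quad J=J_0+(\beta-b)F_0 .
$$
For the law of action, \eqref{rec} gives
\begin{equation}\label{FJ}
\big|F\mp a^{-1}h_x|q|^2\big|+\big|2\tau J+|q|^2\big|\le C_*\eta\,\tilde q^2+Z,\qquad Z\prec(\log\la)\bO_\la^2 .
\end{equation}

By a \emph{cutoff} we mean a function $0\le\chi(x)\le1$, supported in an interval of length $2\ell_\la$, with $|\chi'|\lesssim\tau$. The pair $(\chi F,\chi J)$ satisfies a balance law with source $\chi h_xS+\chi'J$. For both laws,
\begin{equation}\label{L1}
\tau\sup_t\int\chi|F|\,dx\lesssim\ep_\la^2,\qquad\tau\iint|\chi h_xS+\chi'J|\,dxdt\le o(1)\ep_\la^2 .
\end{equation}
This follows from \eqref{E} and Lemma \ref{source}, since $F$ and $\tau J$ are $\prec\bW_\la^2$ except for the part $\la^{-1}\im(\bar qG_q)$ of the energy flux. For that part we use that, by section 6,
\begin{equation}\label{Gq}
(|G_q|+|G_p|)(|q|+|p|)+|\cE|(|q|+|p|)^2\prec\text{admissible terms}+\tau\bO_\la^2 .
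\end{equation}

We shall use the div-curl lemma of \cite{WZ}. If $\partial_tF_j+\partial_xJ_j=S_j$ for $j=1,2$, with compact support in $x$, and $E_j=\sup_t\|F_j\|_{L^1_x}+\|S_j\|_{L^1_{x,t}}$, then
\begin{equation}\label{dc}
\Big|\int_0^TJ_1(x_0,t)\,dt\Big|\le2E_1,\qquad\Big|\iint(J_1F_2-F_1J_2)\,dxdt\Big|\le2E_1E_2 .
\end{equation}
To prove it, differentiate $\int_{x<x_0}F_1$ and $\iint_{x<x'}F_1(x)F_2(x')$ in time.

\subsection{Estimates for the energy}

Integrate the law of action against a cutoff and take the supremum over its translates. By \eqref{FJ} and \eqref{L1},
$$
|q(t)|_\la^2\le C_*|q(0)|_\la^2+C_*\eta\,|q(t)|_\la^2+o(1)\ep_\la^2 .
$$
The second term on the right is absorbed if $\eta$ is small. Now sum \eqref{rec} over the boundedly many $\la$ in $[\mu/C_*,C_*\mu]$. We get $|w_\mu(t)|_\mu\le(C_1+o(1))\ep_\mu$, where $C_1$ depends only on $C_0$ and $L$. We choose $B=4C_1+4$, which improves \eqref{E}.

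Next, $2\tau J+|q|^2\prec\la^{-1/16}\bW_\la^2$. So the first inequality in \eqref{dc}, together with \eqref{Ls}, gives
$$
\int_0^T|q(x_0,t)|^2dt\lesssim(1+\la^{1/16})\ep_\la^2=o(1)\la^{1/8}\ep_\la^2 .
$$
By \eqref{rec} this improves \eqref{Ls}.

\subsection{Estimates for separated frequencies}

Let $\mu<\nu$ be separated. Take cutoffs $\chi_1,\chi_2$ for the frequencies $\mu,\nu$, placed anywhere. By \eqref{equi} and \eqref{H}, if their supports are shorter than a fixed constant, then on the support of $\chi_j$ both $A|R|^2$ and $h_x^2$ equal a constant $a_j$ up to a factor $1+O(\eta)$. Let $\la_1,\la_2$ be the frequencies closest to $a_1\mu$ and $a_2\nu$. Let $q_j=q_{\la_j}^{\iota_j}$, with any signs $\iota_j$, and define
$$
Y=\nu^{1/2}\sup_{x_0}\iint(\chi_1|q_1|^2)(x+x_0,t)\,(\chi_2|q_2|^2)(x,t)\,dxdt .
$$

Apply \eqref{dc} to the two localized laws of action, the first one translated by $x_0$. By \eqref{L1}, $E_1E_2\lesssim(\mu\nu)^{-1/2}\ep_\mu^2\ep_\nu^2$. By \eqref{FJ}, the main part of $J_1F_2-F_1J_2$ is
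$$
\frac{\iota_1\nu^{-1/2}-\iota_2\mu^{-1/2}}{2\sqrt{a_1a_2}}\,|q_1|^2|q_2|^2,
$$
and the coefficient has absolute value at least $\mu^{-1/2}/C_*$. The rest is at most $\mu^{-1/2}$ times
$$
C_*\eta\,\tilde q_1^2\tilde q_2^2+Z,\qquad Z\prec(\log\mu)\,\bO_\mu^2\bW_\nu^2+(\log\nu)\,\bW_\mu^2\bO_\nu^2 .
$$
By \eqref{OW}, $[Z]_\nu\lesssim\mu^{1/8-\delta}\ep_\mu^2\ep_\nu^2$. In the first term we move the cutoffs inside the averages which define $\tilde q_j$. This produces $C_*\eta Y$, with an error $\lesssim\mu^{-1/2}\|q_1\|_{L^\infty}^2\ep_\nu^2\lesssim\ep_\mu^2\ep_\nu^2$. Consequently
$$
Y\le C_*\eta Y+C\mu^{1/8-\delta}\ep_\mu^2\ep_\nu^2,
$$
and $Y\le o(1)\mu^{1/8}\ep_\mu^2\ep_\nu^2$ for $\eta$ small. An interval of length $\ell_\nu$ is covered by a bounded number of sets on which $\chi_1(x+x_0)\chi_2(x)=1$. Thus \eqref{rec} and \eqref{OW} improve \eqref{T}.

\subsection{Estimates in $L^6$}

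Fix $\la$ and a sign. Let $(q_1,p_1)$ correspond to the function $\omega\phi_\pm(\omega)$, and $(q_2,p_2)$ to $\phi_\pm$. Put $r_j=\im(p_j\bar q_j)$. Up to errors bounded by \eqref{Gq}, the system \eqref{qp} gives
$$
D_t|q_j|^2=-2\tau r_j,\qquad D_tr_j=\tau(ae_j-2|p_j|^2).
$$
The function $\mathcal N=p_1\bar q_2-q_1\bar p_2$ satisfies $|\mathcal N|^2=|p_1q_2|^2+|q_1p_2|^2-2n_1n_2+2r_1r_2$. Therefore, with $Y=|q_1|^2r_2+|q_2|^2r_1$,
\begin{equation}\label{mor}
\frac12\big(|q_1|^2e_2+|q_2|^2e_1\big)-\frac2an_1n_2=\frac1a|\mathcal N|^2+\frac1{2\tau}\cD(Y/a)+Z,
\end{equation}
where $Z$ is bounded by $\tau^{-1}\bW_\la^2$ times the expression in \eqref{Gq}. Since $\tau^{-1}\|\bW_\la\|_{L^\infty}^2\lesssim\ep_\la^2$, Lemma \ref{source} and \eqref{OW} give $[Z]_\la\lesssim\la^{1/8}\ep_\la^4$.

Apply \eqref{dc}, with one cutoff $\chi$, to the action of index $1$ and the energy of index $2$. Then exchange the indices and add. The terms with $\beta-b$ cancel, and the integrand is $-\tau^{-1}\chi^2h_x$ times the left side of \eqref{mor}, up to the contributions of the quartic corrections and of $\la^{-1}\im(\bar qG_q)$. These obey the same bound as $Z$, because the factor $\la^{-\delta}$ in \eqref{OW} absorbs the logarithm.

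We integrate the term $\cD(Y/a)$ by parts, using $|D_t\chi|\lesssim1$ and the bound $\int|Y|\,dx\lesssim\ep_\la^4$ on the support of $\chi$. The result is
$$
\|\mathcal N\|_\la\lesssim\la^{1/16}\ep_\la^2 .
$$
Up to terms $\prec\bO_\la$ we have $q_1=p_2$ and $p_1=-i\la^{-1}a\,\da q_2^{(1)}$. So, for $f=|q_2^{(1)}|^2$, the imaginary part of $\mathcal N$ is $-af_\al/2\la$ up to terms $\prec\bO_\la\bW_\la$. By \eqref{OW}, $\|f_x\|_\la\lesssim\la^{17/16}\ep_\la^2$.

On an interval $I$ of length $\ell_\la$ we use the Gagliardo--Nirenberg inequality
$$
\int_If^3dx\lesssim\|f\|_{L^1(I)}^{5/3}\|f_x\|_{L^2(I)}^{4/3}+\ell_\la^{-2}\|f\|_{L^1(I)}^3 .
$$
Here $\|f\|_{L^1(I)}\lesssim\la^{-1/2}\ep_\la^2$ and $\int_0^T\|f_x\|_{L^2(I)}^2dt\lesssim\la^{13/8}\ep_\la^4$. H\"older's inequality in time yields
$$
[f^3]_\la\lesssim T^{1/3}\la^{\frac12-\frac56+\frac{13}{12}}\ep_\la^6+T\ep_\la^6\lesssim T^{1/3}\la^{3/4}\ep_\la^6 .
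$$
By \eqref{rec} and $\bO_\la\prec\la^{-1/16}\bW_\la$, this improves \eqref{S}. The proof of Proposition \ref{apriori} is complete. q.e.d.

\section{The regularization of the data and local existence}

We use the following consequence of \cite[Theorem 1.1]{CCG}. In either geometry, with $\g\ge0$, smooth data which satisfy the arc-chord condition and $\min A>0$ give, for each $k$, a solution of class $H^k$ on some time interval.

\medskip

Proof of Theorem \ref{mainX}: Choose $\delta$ with $\gamma\le s$, and take $\ell_\mu=\mu^{-1/2}$. Different Littlewood--Paley partitions give equivalent norms on $X^s$, so the data have an envelope $N\mu^{-s}$.

Suppose first that the data are smooth. Take a solution with $(R,v)$ continuous in $H^{10}$ on an interval $[0,T^*)$ beyond which it cannot be extended. Proposition \ref{apriori} bounds $w$ in $X^s$, and bounds $|R|$ and $A$ from above and below, up to time $\min(T^*,T_0)$. By \eqref{equi} there is $T\le T_0$, depending only on the quantities listed in the theorem, such that
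$$
\|z_\al(t)-\da z_0\|_{L^\infty}\le\frac1{2\|\F(z_0)\|_{L^\infty}}\qquad\text{for }t<\min(T^*,T).
$$
During that time the arc-chord constant at most doubles.

For any $L'>s$, apply the proposition again with the envelopes $N'\mu^{-\gamma}\min(1,(\mu_0/\mu)^{L'-\gamma})$. Here $N'$ is controlled by the bound already obtained, and $\mu_0$ is large. The time step does not depend on $\mu_0$, so finitely many steps show that $w$ is bounded in $X^{L'}$ up to time $\min(T^*,T)$. If $T^*\le T$, the solution has a smooth limit at $T^*$ which satisfies the arc-chord and Rayleigh--Taylor conditions, and it can be extended. Hence $T^*>T$.

For general data, evaluate the holomorphic extensions of $z_0$ and $\bar V_0$ at $\al-i/j$. This multiplies the Fourier coefficients of $R$ and $v$ by $e^{-\xi/j}$, so the envelope is preserved up to a constant. The regularized data converge in $C^1\times C^{9/16}$. For large $j$ their arc-chord constants and, by \eqref{RT}, their functions $A$ obey uniform bounds. We obtain smooth solutions on a common interval $[0,T]$.

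By the bounds following \eqref{Linf} and the Arzel\`a--Ascoli theorem, a subsequence converges uniformly in time: $R$ in $C^{1/16}\cap H^{5/16}$, and $v,b$ in $C^{9/16}\cap H^{13/16}$. Then $A$ converges uniformly, and so do the means of $z$ and $V$, by \eqref{zV}. This allows us to pass to the limit in (\ref{zV}--\ref{bA}), and the envelope bound is inherited.

Finally, $P+\frac12|u|^2$ is harmonic for the smooth solutions. Hence
$$
P\circ\Phi=\tfrac12\big(\mathcal P[|V|^2]-|\mathcal P[V]|^2\big)-\g_*\im\zeta,\qquad u\circ\Phi=\mathcal P[V],
$$
where $\mathcal P$ is the Poisson extension. So the domains, velocities and pressures converge uniformly, and the weak form of \eqref{euler} with its boundary conditions passes to the limit. q.e.d.

\medskip

Proof of Theorem \ref{main}: Put $s=k-1$. Since $\da z_0$ is continuous and does not vanish, $1/\da z_0$ has the same Sobolev or H\"older regularity as $\da z_0$. Part (b) follows from Theorem \ref{mainX} and the inclusions $C^s\subset X^s\subset C^{s-\frac14}$.

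In part (a) we have $w(0)\in H^s$ with $s-\frac14>\frac5{16}$, so Theorem \ref{mainX} applies. Choose $\gamma<s-\frac14<L$, take $\ell_\mu=1$, and use the envelope
$$
\ep_\mu=\mu^{-L}+\sup_\nu\ \nu^{1/4}\|w_\nu(0)\|_{L^2}\min\big((\nu/\mu)^\gamma,(\nu/\mu)^L\big).
$$
By Young's inequality $\mu^{s-1/4}\ep_\mu$ is square summable. After reducing $T$ if necessary, Proposition \ref{apriori} gives
$$
\sup_{t\le T}\mu^s\|w_\mu(t)\|_{L^2}\lesssim\mu^{s-1/4}\ep_\mu
$$
for the regularized solutions, and hence for their limit. Each $w_\mu$ is continuous in time, so $w\in C([0,T];H^s)$. This is the assertion. q.e.d.

\end{document}
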